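\documentclass{article}

\usepackage{amsmath,amssymb}
\newtheorem{Def}{Definition}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Rem}{Remark}
\newtheorem{Cor}{Corollary}
\newtheorem{Question}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ham}{\mathrm{Ham}^c}
\newcommand{\supp}{\mathrm{supp}\,}
\newenvironment{pf}[1][Proof]{\par\medskip\noindent\textrm{#1}: }{\hfill$\Box$\par\medskip}

\begin{document}
\title{The energy-capacity inequality and its failure on non-compact symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The sharp energy-capacity inequality bounds the $\pi_1$-sensitive Hofer-Zehnder capacity of a set by its displacement energy. It is due to Usher for closed symplectic manifolds and to Sugimoto for convex ones, and Usher asked whether it extends to non-compact manifolds. We show that in every dimension $2n\ge 4$ it does not, even up to a constant and even for the Gromov width. In fact, we construct an explicit symplectic form on $\R^{2n}$ for which Hofer's norm vanishes identically. So the energy-capacity inequality, the non-degeneracy theorem and the non-squeezing theorem of Lalonde and McDuff all need a hypothesis at infinity. Hofer's norm also vanishes on the symplectization of every overtwisted contact manifold. In the positive direction, we prove the sharp inequality on all tame strongly semi-positive manifolds, which improves Schlenk's constant $4$ to $1$.
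\end{abstract}

\section{Introduction}
The size of a subset of a symplectic manifold can be measured from inside, by a capacity, or from outside, by the energy which is needed to displace it. Energy-capacity inequalities compare the two measurements. In \cite{LM}, Lalonde and McDuff state the inequality
\begin{equation}\label{LMineq}
\textrm{Gromov width}\le 2\times \textrm{displacement energy}
\end{equation}
for an arbitrary symplectic manifold $M$. They derive it from a non-squeezing theorem for $M\times B^2$, and they deduce from it that Hofer's norm is non-degenerate.

The Hofer-Zehnder capacity is at least as large as the Gromov width, and its finiteness produces closed characteristics. The strongest form of the corresponding inequality is
\begin{equation}\label{sharp}
\pi_1\textrm{-sensitive Hofer-Zehnder capacity}\le \textrm{displacement energy}.
\end{equation}
It was obtained by Hofer and Zehnder for the standard $\R^{2n}$ (\cite{HZ}), by Frauenfelder, Ginzburg and Schlenk for aspherical manifolds which are closed or convex (\cite{FGS}), by Usher for all closed manifolds (\cite{U}), and by Sugimoto for all convex manifolds (\cite{Su}). Usher's theorem also covers manifolds whose compact pieces embed in closed ones in a way compatible with $\pi_1$. On tame manifolds satisfying a semi-positivity condition, Schlenk proved (\ref{sharp}) with an extra factor $4$ (\cite{Sch}). The possibility that an inequality of this kind holds on all symplectic manifolds is mentioned in \cite[Section 2.3.3]{CHLS}, and the non-compact case is raised as a problem in \cite{U}.

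We show here that the hypothesis at infinity cannot be removed. For every $n\ge2$ there is a symplectic form on $\R^{2n}$ for which arbitrarily large balls have displacement energy zero, and for which every compactly supported Hamiltonian diffeomorphism has Hofer norm zero. Thus (\ref{sharp}) fails in general, and so does (\ref{LMineq}). For $n\ge 3$, the almost existence theorem near displaceable hypersurfaces fails as well. On the other hand, we prove (\ref{sharp}) on the manifolds considered by Schlenk. These include all tame $4$-manifolds and all twisted cotangent bundles of closed manifolds.

The counterexamples are elementary. We remove from a half of $T^*(\T^{n-1}\times\R)$ a submanifold of codimension two which is invariant under one translation and under the fibrewise dilations. Then we write down a Lagrangian torus which links this submanifold. The torus is incompressible in the complement, and the translation displaces it. In the universal cover its neighborhood unrolls to a set which contains balls of every size, all displaceable with bounded energy. The dilations make this energy as small as we like.

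The closest earlier examples concern Lagrangian submanifolds. Closed exact Lagrangians in symplectizations come from the work of Muller \cite{Mul}, Murphy \cite{Mur} and Dimitroglou Rizell \cite{DR}. A rescaling argument of Sikorav, recorded in \cite{Ch}, shows that their displacement energy vanishes. We adapt that argument to open sets. Unrolling an incompressible Lagrangian in the universal cover is an idea of Lalonde and Polterovich \cite{LP}, who used it to prove rigidity.

\section{Main results}
Symplectic manifolds are connected and have no boundary, unless we say otherwise. Our conventions are those of \cite{Su}. A compactly supported Hamiltonian $H:[0,1]\times M\to\R$ has the vector field given by $\omega(X_{H_t},\cdot)=-dH_t$, the flow $\phi_H^t$ and the time one map $\phi_H$. These maps form the group $\Ham(M)$. We put
\begin{gather*}
\|H\|=\int_0^1(\max H_t-\min H_t)\,dt,\qquad \|\phi\|=\inf\{\|H\|\mid \phi_H=\phi\},\\
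e(A,M)=\inf\{\|\phi\|\mid \phi\in\Ham(M),\ \phi(A)\cap A=\emptyset\}.
\end{gather*}
Requiring $H$ to be periodic in time gives the same numbers. Hofer's norm $\|\cdot\|$ is subadditive and invariant under inversion and conjugation. We keep the word ``norm'' even when it is degenerate.

Let $\mathcal{H}(A,M)$ be the set of functions $H\ge 0$ in $C^\infty_c(M)$ with $\supp H\subset A$ such that $H^{-1}(0)$ and $H^{-1}(\max H)$ have non-empty interior.
\begin{Def}
A function $H\in\mathcal{H}(A,M)$ is HZ-admissible if all its non-constant periodic orbits have period at least $1$. It is HZ$^\circ$-admissible if this holds for those orbits which are contractible in $M$. The suprema of $\max H$ over these two classes are denoted by $c_{HZ}(A)$ and $c^\circ_{HZ}(A,M)$.
\end{Def}
We write $B^{2n}(r)$ for the standard closed ball of radius $r$. If $\dim M=2n$ and $B^{2n}(r)$ embeds symplectically in $A$, then (\cite{HZ})
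\begin{equation}\label{chain}
\pi r^2\le c_{HZ}(A)\le c_{HZ}^\circ(A,M).
\end{equation}
A symplectic manifold is convex if it is exhausted by compact domains which have an outward pointing Liouville vector field near the boundary.

\begin{Thm}[Usher \cite{U}, Sugimoto \cite{Su}]\label{known}
If $(M,\omega)$ is closed or convex, then $c^\circ_{HZ}(A,M)\le e(A,M)$ for all $A\subset M$.
\end{Thm}

\begin{Question}[\cite{U}, see {\cite[Question 1]{Su}}]
Is the same inequality true on every non-compact symplectic manifold?
\end{Question}

Our main theorem gives a negative answer.

\begin{Thm}\label{main}
For every $n\ge 2$ there is a symplectic manifold $E$, diffeomorphic to $\R^{2n}$, with the following properties.
\begin{enumerate}
\item $\|\phi\|=0$ for every $\phi\in\Ham(E)$.
\item Every ball $B^{2n}(r)$ embeds symplectically in $E$, and $e(A,E)=0$ for every compact $A\subset E$.
\item $B^{2n+2}(r)$ embeds symplectically in $E\times B^2(\epsilon)$ for all $r,\epsilon>0$.
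\end{enumerate}
\end{Thm}

Every non-compact symplectic surface is convex, since each boundary circle of a compact subsurface has an outward pointing Liouville vector field nearby. So Theorems \ref{known} and \ref{main} and (\ref{chain}) settle the question in all dimensions.

\begin{Cor}
The inequality $c^\circ_{HZ}\le e$ holds on all symplectic surfaces. For $n\ge2$, there is no constant $C$ such that $c^\circ_{HZ}$, $c_{HZ}$ or the Gromov width is bounded by $C\times e$ on all symplectic manifolds of dimension $2n$.
\end{Cor}

\begin{Rem}
{\rm Theorem \ref{main} contradicts Theorem 1.1, Corollary 1.2 and Theorem 1.4 of \cite{LM} in the generality in which they are stated there and quoted in \cite{U,Su}. We have not isolated the step of \cite{LM} which fails for non-compact manifolds. For closed manifolds, (\ref{LMineq}), non-degeneracy and non-squeezing also follow from \cite{U} and are not in question. Our proof of Theorem \ref{main} uses only explicit formulas, Weinstein's neighborhood theorem and elementary facts about Hamiltonian flows.}
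\end{Rem}

The capacity of a displaceable set can even be infinite.

\begin{Thm}\label{infinite}
Let $n\ge2$. In each of the following statements, $A$ is a relatively compact open subset of the ambient manifold.
\begin{enumerate}
\item There are a bounded domain $X_0$ in the standard $\R^{2n}$ and $A\subset X_0$ with $c^\circ_{HZ}(A,X_0)=\infty$ and $e(A,X_0)<\infty$.
\item There are an exact symplectic $2n$-manifold $M$ and $A\subset M$ with $c^\circ_{HZ}(A,M)=\infty$ and $e(A,M)=0$.
\item If $n\ge3$, there are a symplectic $2n$-manifold $M'$ and $A\subset M'$ with $c_{HZ}(A)=\infty$ and $e(A,M')=0$. Moreover, an open subset of $A$ is foliated by closed hypersurfaces $\Sigma_t$, $0<t<\delta$, none of which has a closed characteristic.
\end{enumerate}
\end{Thm}

The degeneracy also occurs in a familiar class of manifolds. The symplectization of a cooriented contact manifold $(Y,\ker\alpha)$ is $SY=((0,\infty)\times Y,d(r\alpha))$. Overtwistedness is meant in the sense of \cite{BEM}.

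\begin{Thm}\label{ot}
Let $Y$ be a connected cooriented overtwisted contact manifold of dimension at least $3$. Then Hofer's norm vanishes identically on $\Ham(SY)$.
\end{Thm}

We now turn to the positive result.

\begin{Def}
Let $(M,\omega)$ have dimension $2n$.
\begin{itemize}
\item It is tame if there are an almost complex structure $J$, a complete Riemannian metric with sectional curvature bounded above and injectivity radius bounded away from zero, and constants $C_1,C_2>0$ such that $\omega(v,Jv)\ge C_1|v|^2$ and $|\omega(v,v')|\le C_2|v||v'|$.
\item It is strongly semi-positive if no $a\in\pi_2(M)$ satisfies both $\omega(a)>0$ and $2-n\le c_1(a)<0$.
\end{itemize}
\end{Def}

\begin{Thm}\label{tame}
Let $(M,\omega)$ be tame and strongly semi-positive. Then every $A\subset M$ satisfies
\begin{equation*}
c^\circ_{HZ}(A,M)\le e(A,M).
\end{equation*}
If $M\times T^*S^1$ is strongly semi-positive too, then, with $S^1$ the zero section,
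\begin{equation*}
c^\circ_{HZ}(A,M)\le e(A\times S^1,M\times T^*S^1).
\end{equation*}
\end{Thm}

\begin{Rem}
{\rm Both inequalities were proved with the factor $4$ in \cite{Sch}. Small Darboux balls show that the factor $1$ is optimal. Strong semi-positivity is automatic if $\dim M\le4$, or if $\omega$ or $c_1$ vanishes on $\pi_2(M)$. In particular $E$ satisfies it, so tameness cannot be omitted. We do not know how to omit semi-positivity for general tame manifolds, so Theorem \ref{tame} complements Theorem \ref{known} and does not contain it.}
\end{Rem}

\section{A displaceable incompressible Lagrangian torus}
We fix $n\ge2$ and write $\T=\R/2\pi\Z$. On $T^*(\T^{n-1}\times\R)$ we use coordinates $q_1,\dots,q_{n-1}\in\T$, $q_n\in\R$ and $p\in\R^n$, and the forms $\lambda=\sum p_i\,dq_i$ and $\omega=d\lambda$. Define
\begin{equation*}
w=(q_n-\sin q_1)+\sqrt{-1}\,p_1,\qquad X=\{(q,p)\mid w\neq0,\ p_n>0\}.
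\end{equation*}
We have $X=P\times(0,\infty)$, where the last coordinate is $p_n$. The functions $(q_1,\dots,q_{n-1},w,p_2,\dots,p_{n-1})$ identify $P$ with $\T^{n-1}\times(\mathbb{C}\setminus\{0\})\times\R^{n-2}$. Hence
\begin{equation*}
\Theta=(q_1,\dots,q_{n-1},\arg w):X\longrightarrow\T^n
\end{equation*}
is a homotopy equivalence.

\begin{Def}
$E=\widetilde P\times(0,\infty)$ is the universal cover of $X$, with the pulled back symplectic form.
\end{Def}
Thus $\widetilde P$ is diffeomorphic to $\R^{2n-1}$ and $E$ to $\R^{2n}$. Functions and forms on $X$ keep their names on $E$. We use two families of maps, each defined on both $X$ and $E$.
\begin{itemize}
\item The translation $\tau_t$ ($t\ge0$) adds $40t$ to $p_n$. It is the Hamiltonian flow of $K=-40q_n$.
\item The dilation $\mu_s$ ($s>0$) is the time $\log s$ map of the vector field $\sum p_i\partial_{p_i}$. On $X$ it is $(q,p)\mapsto(q,sp)$, which preserves the conditions $w\ne0$ and $p_n>0$. So the vector field is complete on $X$, and hence on $E$. We have $\mu_s^*\lambda=s\lambda$.
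\end{itemize}

\begin{Lem}\label{torus}
There is a Lagrangian embedding $\iota:\T^n\to X$ such that $\Theta\circ\iota$ induces the identity of $\pi_1(\T^n)$. Its image lies in
\begin{equation*}
W=\{(q,p)\in X\mid |q_n|<3,\ 1<p_n<39,\ |p_i|<6\textrm{ for }i<n\}.
\end{equation*}
\end{Lem}

\begin{pf}
For $(x,\theta)\in\T^2$, put
\begin{gather*}
g=\tfrac12\sin2x-4\cos\theta\cos x,\qquad S=g\sin^3\theta,\\
b=\tfrac32\,g\cos\theta+2\sin^2\theta\cos x .
\end{gather*}
Then $|b|\le\frac{27}{4}+2<9$, and
\begin{equation*}
\partial_xS=\sin^3\theta\,(\cos2x+4\cos\theta\sin x),\qquad \partial_\theta S=2b\sin^2\theta .
\end{equation*}
Writing $x=x_1$, we define $\iota(x_1,\dots,x_{n-1},\theta)$ by
\begin{gather*}
q_i=x_i\ \ (i<n),\qquad q_n=2\cos\theta,\\
p_1=\partial_xS,\qquad p_i=0\ \ (1<i<n),\qquad p_n=20+(10-b)\sin\theta .
\end{gather*}
The inequalities in the definition of $W$ hold, because $1<10-b<19$ and $|\partial_xS|\le5$.

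The point $(q,p)$ determines the $x_i$, the number $\cos\theta$, and the sign of $\sin\theta$, which is the sign of $p_n-20$. So $\iota$ is injective. If $\sin\theta\ne0$ then $\partial_\theta q_n\neq0$, and if $\sin\theta=0$ then $\partial_\theta p_n=(10-b)\cos\theta\ne0$. So $\iota$ is an immersion. It is Lagrangian because the form
\begin{equation*}
\iota^*\lambda=dS-2\sin\theta\,(20+10\sin\theta)\,d\theta
\end{equation*}
is closed.

Next, we have
\begin{equation*}
w\circ\iota=(2\cos\theta-\sin x)+\sqrt{-1}\,\sin^3\theta\,(\cos2x+4\cos\theta\sin x).
\end{equation*}
Suppose that the real part vanishes. Then $|\cos\theta|\le\frac12$, and the imaginary part is
\begin{equation*}
\sin^3\theta\,(\cos2x+2\sin^2x)=\sin^3\theta\neq0 .
\end{equation*}
So the image of $\iota$ lies in $X$. For $\theta=0$ we have $w\circ\iota=2-\sin x>0$, so $\arg w$ has degree $0$ on each $x_i$-circle. For $x=0$ we have $w\circ\iota=2\cos\theta+\sqrt{-1}\sin^3\theta$, so $\arg w$ has degree $1$ on the $\theta$-circle. This proves the claim about $\Theta\circ\iota$.
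\end{pf}

Let $D_\delta\subset\R^n$ be the open ball of radius $\delta$. From now on, $(x,y)$ denotes a point of $\T^n\times D_\delta$ or of $\R^n\times D_\delta$, with the form $\sum dy_i\wedge dx_i$. For small $\delta$, Weinstein's neighborhood theorem extends $\iota$ to a symplectic embedding
\begin{equation*}
j:\T^n\times D_\delta\longrightarrow X
\end{equation*}
whose image $U$ has compact closure $\overline U\subset W$. We choose a lift
\begin{equation*}
\widetilde j:\R^n\times D_\delta\longrightarrow E
\end{equation*}
and call its image $\widetilde U$. The map $\widetilde j$ is a symplectic embedding. Indeed, if two points have the same image, the segment between them projects to a loop in $\T^n\times D_\delta$ whose image under $j$ is contractible in $X$. By Lemma \ref{torus} the loop itself is contractible, so the two points coincide.

\begin{Lem}\label{displace}
Let $C\subset\widetilde U$ be compact and let $N\ge1$. There is $\psi\in\Ham(E)$ with $\|\psi\|\le240$ such that $C,\psi(C),\dots,\psi^N(C)$ are pairwise disjoint.
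\end{Lem}

\begin{pf}
The compact set $\bigcup_{0\le t\le N}\tau_t(C)$ lies in $\{|q_n|<3\}$. Choose $\chi:E\to[0,1]$ equal to $1$ near this set and with compact support in $\{|q_n|<3\}$. Then $|\chi K|\le120$, so $\psi=\phi_{\chi K}$ has norm at most $240$. For $0\le k\le N$, the set $\psi^k(C)=\tau_k(C)$ lies in $\{1+40k<p_n<39+40k\}$.
\end{pf}

For $a>r/\delta$, the map
\begin{equation}\label{ball}
(x,y)\longmapsto\widetilde j(ax,y/a)
\end{equation}
embeds $B^{2n}(r)$ symplectically in $\widetilde U$. By Lemma \ref{displace} the image has displacement energy at most $240$, whatever $r$ is. This already disproves (\ref{LMineq}) and (\ref{sharp}) on $E$.

\section{Vanishing of Hofer's norm}
We first bound the norm of all maps generated in $\widetilde U$. The argument is a version of the commutator trick of Burago, Ivanov and Polterovich (\cite{BIP}).

\begin{Lem}\label{bounded}
If $H$ has compact support in $[0,1]\times\widetilde U$, then $\|\phi_H\|\le480$ in $\Ham(E)$.
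\end{Lem}

\begin{pf}
Let $C\subset\widetilde U$ be a compact set containing all $\supp H_t$. Fix $N$ and take $\psi$ from Lemma \ref{displace}. For a map $a$ supported in $C$, write $a^{(k)}=\psi^ka\psi^{-k}$. Such maps commute when their upper indices are different elements of $\{0,\dots,N\}$. Put $a_k=\phi_H^{1-k/N}$, so that $a_0=\phi_H$ and $a_N=\mathrm{id}$, and let $\Phi=\prod_{k=0}^{N-1}a_k^{(k)}$. Then
\begin{equation*}
\Phi\psi\Phi^{-1}\psi^{-1}=\phi_H\circ R,\qquad R=\prod_{k=1}^N(a_ka_{k-1}^{-1})^{(k)} .
\end{equation*}
The commutator has norm at most $\|\Phi\psi\Phi^{-1}\|+\|\psi^{-1}\|\le480$. The map $a_ka_{k-1}^{-1}$ is generated by $-\frac1NH(1-\frac{k-1+t}{N},\cdot)$. So $R$ is generated by a sum of Hamiltonians with disjoint supports, each bounded in absolute value by $\max|H|/N$. Hence $\|\phi_H\|\le480+2\max|H|/N$, and we let $N\to\infty$.
\end{pf}

We need the usual extension principle. Let $f_s:O\to M$, $s_0\le s\le s_1$, be a smooth family of symplectic embeddings of a convex open set $O\subset\R^{2n}$ in a $2n$-manifold, and let $C\subset O$ be compact. Then
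\begin{equation}\label{ext}
\textrm{there is }\sigma\in\Ham(M)\textrm{ with }\sigma\circ f_{s_0}=f_{s_1}\textrm{ on }C.
\end{equation}
Indeed, the vector field $(\partial_sf_s)\circ f_s^{-1}$ on $f_s(O)$ is symplectic, hence Hamiltonian. We multiply its Hamiltonian by $\chi\circ f_s^{-1}$, where $\chi\in C^\infty_c(O)$ equals $1$ near $C$.

\begin{Lem}\label{zero}
If $H$ has compact support in $[0,1]\times\widetilde U$, then $\|\phi_H\|=0$ in $\Ham(E)$.
\end{Lem}

\begin{pf}
For any compactly supported $G$, the flow $\mu_s\phi_G^t\mu_s^{-1}$ is generated by $sG_t\circ\mu_s^{-1}$. Therefore $\|\mu_s\phi\mu_s^{-1}\|=s\|\phi\|$ for all $\phi\in\Ham(E)$. For $s\ge1$, define
\begin{equation*}
f_s:\R^n\times D_\delta\longrightarrow E,\qquad f_s(x,y)=\mu_s^{-1}\big(\widetilde j(sx,y)\big).
\end{equation*}
The map $(x,y)\mapsto(sx,y)$ multiplies the symplectic form by $s$, and $\mu_s^{-1}$ divides it by $s$. So the $f_s$ are symplectic embeddings, and $f_1=\widetilde j$.

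Choose a compact set $C$ such that $\widetilde j(C)$ contains all $\supp H_t$, and fix $s>1$. By (\ref{ext}), there is $\sigma\in\Ham(E)$ with $\sigma\circ\widetilde j=f_s$ on $C$. The map $\mu_s\sigma\phi_H\sigma^{-1}\mu_s^{-1}$ is generated by a Hamiltonian supported in $\mu_s(f_s(C))\subset\widetilde U$. Lemma \ref{bounded} gives
\begin{equation*}
s\|\phi_H\|=\|\mu_s\sigma\phi_H\sigma^{-1}\mu_s^{-1}\|\le480 .
\end{equation*}
Since $s$ is arbitrary, $\|\phi_H\|=0$.
\end{pf}

The next lemma follows from Banyaga's fragmentation argument (\cite{B}), which we recall in the proof.

\begin{Lem}\label{spread}
Let $V$ be a non-empty open subset of a symplectic manifold $M$. Assume that $\|\phi_H\|=0$ in $\Ham(M)$ whenever $H$ has compact support in $[0,1]\times V$. Then Hofer's norm vanishes identically on $\Ham(M)$.
\end{Lem}

\begin{pf}
The sets $\sigma(V)$, $\sigma\in\Ham(M)$, have the same property as $V$. They cover $M$, since $M$ is connected. Given a compactly supported $G$, choose finitely many of these sets $V_i$ and functions $\chi_i\in C_c^\infty(V_i)$ with $\sum\chi_i=1$ on all $\supp G_t$. Let $\phi_i^t$ be the flow of $(\chi_1+\dots+\chi_i)G$ starting at a time $t_0$, and let $\phi_0^t=\mathrm{id}$. The path $(\phi_{i-1}^t)^{-1}\phi_i^t$ is generated by $(\chi_iG_t)\circ\phi_{i-1}^t$. This function is supported in $V_i$ for $0\le t-t_0\le\eta$, where $\eta>0$ can be chosen independently of $t_0$. So the flow of $G$ over any time interval of length at most $\eta$ is a product of maps of norm zero. Hence $\|\phi_G\|=0$.
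\end{pf}

\begin{pf}[Proof of Theorem \ref{main}]
Part 1 follows from Lemmas \ref{zero} and \ref{spread}.

The balls of part 2 are given by (\ref{ball}). A compact set $A\subset E$ is displaced by $\tau_t$ for large $t$. Cutting off $K$ away from the trace of $A$, we displace $A$ by an element of $\Ham(E)$. So $e(A,E)=0$ by part 1.

For part 3 we use a wrapping map of the kind introduced in \cite{LM}:
\begin{gather*}
\Psi:\widetilde U\times(0,\infty)\times(0,1)\longrightarrow E\times(\R/\Z)\times(-120,121),\\
\Psi(z,t,h)=(\tau_t(z),\ t\bmod1,\ h-K(z)).
\end{gather*}
Both sides carry the form $\omega+dh\wedge dt$. The map $(z,t)\mapsto\tau_t(z)$ pulls $\omega$ back to $\omega+dK\wedge dt$, so $\Psi$ is symplectic. If $\Psi(z,t,h)=\Psi(z',t',h')$, then $t-t'\in\Z$ and $p_n(z')-p_n(z)=40(t-t')$. Since $1<p_n<39$ on $\widetilde U$, we get $t=t'$, and then $z=z'$ and $h=h'$. So $\Psi$ is an embedding.

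Every ball $B^{2n+2}(r)$ embeds in the domain of $\Psi$, by a linear map as in (\ref{ball}) and a translation. The annulus $(\R/\Z)\times(-120,121)$ has area $241$ and embeds in $B^2(9)$. So every ball embeds in $E\times B^2(9)$. Finally, the map $(z,\zeta)\mapsto(\mu_s(z),\sqrt s\,\zeta)$ multiplies the symplectic form by $s$ and sends $E\times B^2(9)$ onto $E\times B^2(9\sqrt s)$. Hence the latter also contains balls of every radius, for every $s>0$.
\end{pf}

To pass to other symplectizations we use the following standard fact.

\begin{Lem}\label{unique}
Let $M$ be a symplectic $2n$-manifold with a complete Liouville vector field. Let $f$ and $g$ be symplectic embeddings of a neighborhood of $B=B^{2n}(r)$ in $M$. Then $\sigma\circ g=f$ on $B$ for some $\sigma\in\Ham(M)$.
\end{Lem}

\begin{pf}
Since $M$ and $\mathrm{Sp}(2n)$ are connected, $\Ham(M)$ acts transitively on symplectic frames. So we may assume that $f(0)=g(0)$ and $df(0)=dg(0)$. Put $u=f^{-1}\circ g$ near $0$. On a small ball, the maps $v\mapsto f(u(av)/a)$, $0<a\le1$, extend smoothly to $a=0$ and connect $f$ to $g$. By (\ref{ext}), there are $t\in(0,1)$ and $\psi\in\Ham(M)$ with $\psi\circ g=f$ on $tB$.

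Let $\nu_s$ be the time $\log s$ map of the Liouville vector field. For $t\le a\le1$, consider the symplectic embeddings $f_a(v)=\nu_{a^2}^{-1}(f(av))$ and $g_a(v)=\nu_{a^2}^{-1}(g(av))$. By (\ref{ext}), on $B$ the map $f_t$ differs from $f$, and $g_t$ from $g$, by an element of $\Ham(M)$. Moreover $f_t=(\nu_{t^2}^{-1}\psi\nu_{t^2})\circ g_t$ on $B$, and $\nu_{t^2}^{-1}\psi\nu_{t^2}\in\Ham(M)$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{ot}]
We use the following result of Borman, Eliashberg and Murphy \cite[Corollary 1.4]{BEM}: an open ball with any cooriented contact structure admits a contact embedding, preserving coorientations, in any connected overtwisted contact manifold of the same dimension. We only need it for balls which are relatively compact in a larger contact manifold.

Let $\dim Y=2n-1$. The hypersurface $Y_0=\{p_n=1\}\subset E$ is diffeomorphic to $\R^{2n-1}$ and carries the contact form $\lambda|_{Y_0}$. The map $(r,z)\mapsto\mu_r(z)$ identifies $SY_0$ with $E$. Each compact subset of $E$ lies in the symplectization of a relatively compact ball in $Y_0$, and contact embeddings which preserve coorientations lift to symplectizations. So each compact subset of $E$ has a neighborhood which embeds symplectically in $SY$.

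Fix a small closed ball $B\subset\R^n\times D_\delta$ centered at $0$, and a Darboux embedding $f$ of a neighborhood of $B$ in $SY$. Let $H$ have compact support in $[0,1]\times\mathrm{Int}B$, and let $\epsilon>0$. By Lemma \ref{zero}, there is a compactly supported $G$ on $E$ with $\phi_G=\phi_{H\circ\widetilde j^{-1}}$ and $\|G\|<\epsilon$. Let $k$ embed a neighborhood of $\widetilde j(B)$ and of the support of $G$ in $SY$. Then
\begin{equation*}
\phi_{H\circ(k\circ\widetilde j)^{-1}}=\phi_{G\circ k^{-1}}
\end{equation*}
has norm less than $\epsilon$ in $\Ham(SY)$. By Lemma \ref{unique}, this map is conjugate to $\phi_{H\circ f^{-1}}$, which does not depend on $\epsilon$. So $\|\phi_{H\circ f^{-1}}\|=0$, and Lemma \ref{spread} applies with $V=f(\mathrm{Int}B)$.
\end{pf}

\section{Displaceable sets of infinite capacity}
In this section we prove Theorem \ref{infinite}. A function $H=H(y)$ on $U=j(\T^n\times D_\delta)$ has the orbits $t\mapsto j(x+t\nabla H(y),y)$. Such an orbit closes up at time $T>0$ if and only if
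\begin{equation}\label{orbit}
T\,\nabla H(y)=2\pi k,\qquad k\in\Z^n .
\end{equation}
By Lemma \ref{torus}, its image under $\Theta$ represents $k\in\pi_1(\T^n)$. In particular, no non-constant closed orbit is contractible in $X$. For each $c>0$, we fix a compactly supported function $H_c:D_\delta\to[0,c]$ which equals $c$ near $0$. We regard it as a function on $U$ and extend it by zero.

\begin{pf}[Proof of part 1]
Let $X_0$ be the component of
\begin{equation*}
\{(q,p)\in X\mid|q_n|<3,\ |p_i|<100\textrm{ for all }i\}
\end{equation*}
which contains $\overline U$. The cylinder $\T\times(-100,100)$ is symplectomorphic to a bounded planar annulus. So $X_0$ is symplectomorphic to a bounded domain in the standard $\R^{2n}$. It contains $\tau_t(\overline U)$ for $0\le t\le1$, and the cut-off in the proof of Lemma \ref{displace} gives $e(U,X_0)\le240$. All $H_c$ are HZ$^\circ$-admissible in $X_0$, so $c^\circ_{HZ}(U,X_0)=\infty$.
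\end{pf}

\begin{pf}[Proof of part 2]
We attach a copy of $E$ to $P\times(0,100)$. Choose a small open ball $O\subset P$ and identify it with one of its lifts in $\widetilde P$. Let $M$ be obtained from the three pieces
\begin{equation*}
P\times(0,100),\qquad O\times(0,\infty),\qquad\widetilde P\times(100,\infty)
\end{equation*}
by gluing the first two along $O\times(0,100)$ and the last two along $O\times(100,\infty)$. The function $p_n$ is continuous on $M$, and two points with the same value of $p_n$ lie in a common piece. So $M$ is a connected Hausdorff manifold. The projections of the pieces define a local diffeomorphism $\varpi:M\to X$, and we give $M$ the form $d(\varpi^*\lambda)$.

A translation in $p_n$ identifies the third piece symplectically with $E$. By Theorem \ref{main} and Lemma \ref{spread}, Hofer's norm vanishes on $\Ham(M)$. The first piece contains $X_0$, so $U$ is displaceable in $M$, and therefore $e(U,M)=0$. If a loop in $U$ is contractible in $M$, then applying $\varpi$ shows that it is contractible in $X$. So all $H_c$ are HZ$^\circ$-admissible in $M$, and $c^\circ_{HZ}(U,M)=\infty$.
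\end{pf}

\begin{pf}[Proof of part 3]
We destroy the non-contractible orbits by an irrational twist, in the spirit of Zehnder's example on tori (\cite{Z}). Take $M$ and $U$ from part 2 in dimension $2m$, where $m=n-1\ge2$. Choose real numbers $\gamma_i$ such that $1,\gamma_1,\dots,\gamma_m$ are linearly independent over $\mathbb{Q}$. Let $\beta$ be the pull-back under $\Theta\circ\varpi$ of the closed form $\sum\gamma_i\,d\vartheta_i$ on $\T^m$. With coordinates $(u,v)$ on $\T^2$, we put
\begin{equation*}
M'=M\times\T^2,\qquad\omega'=\omega+(du-\beta)\wedge dv,\qquad A=U\times\T^2 .
\end{equation*}
Locally $\beta=df$, and replacing $u$ by $u-f$ turns $\omega'$ into a product form. So $\omega'$ is symplectic. The pull-back to $M'$ of a Hamiltonian $G$ on $M$ has the vector field $X_G+\beta(X_G)\partial_u$. Thus its flow covers the flow of $G$. Pulling back preserves compactness of the support and the number $\|G\|$, so $e(A,M')\le e(U,M)=0$.

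Now consider a closed orbit of the pull-back of a function $H(y)$. Its projection to $U$ satisfies (\ref{orbit}) for some $k\in\Z^m$. Along the orbit, $u$ increases by $2\pi\sum\gamma_ik_i$, and this number must lie in $2\pi\Z$. Hence $k=0$, so $\nabla H(y)=0$ and the orbit is constant. Taking $H=H_c$, we obtain $c_{HZ}(A)=\infty$. Taking $H=|y|^2$, we see that the regular level sets $\Sigma_t=j(\{|y|=t\})\times\T^2$, $0<t<\delta$, have no closed characteristics.
\end{pf}

\section{Proof of the sharp energy-capacity inequality on tame manifolds}
A time-independent function $F\in C_c^\infty(M)$ is called slow if all its non-constant contractible periodic orbits have period greater than $1$. Tameness and semi-positivity enter our proof only through the following theorem, which builds on the work of McDuff and Slimowitz (\cite{MS}).

\begin{Thm}[Schlenk {\cite[Theorem 1.3]{Sch}}]\label{minimal}
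Let $(M,\omega)$ be tame and strongly semi-positive, and let $F\in C^\infty_c(M)$ be slow. Then $\|F\|\le\|G\|$ for every compactly supported $G$ such that the paths $\{\phi_G^t\}_{0\le t\le1}$ and $\{\phi_F^t\}_{0\le t\le1}$ are homotopic in $\Ham(M)$ with fixed end points.
\end{Thm}

In \cite{Sch}, the factor $4$ comes from a curve shortening procedure. We apply Theorem \ref{minimal} to the difference of an admissible function and its displaced copy. This doubles the oscillation, and the resulting flow is a single commutator.

\begin{pf}[Proof of Theorem \ref{tame}]
Let $H\in\mathcal{H}(A,M)$ be HZ$^\circ$-admissible, and let $L$ be a compactly supported Hamiltonian such that $\phi_L$ displaces $\supp H$. The first inequality follows once we show that
\begin{equation}\label{goal}
\max H\le\|L\| .
\end{equation}
Fix $0<a<1$ and put
\begin{equation*}
F=aH-aH\circ\phi_L^{-1}.
\end{equation*}
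The two terms have disjoint supports, so $\|F\|=2a\max H$. A non-constant orbit of $F$ is either an orbit of $aH$ or the image under $\phi_L$ of a reversed orbit of $aH$. If it is closed and contractible, its period is at least $1/a>1$. So $F$ is slow.

Consider the square
\begin{equation*}
\Gamma(t,s)=\phi_{aH}^t\,\phi_L^s\,(\phi_{aH}^t)^{-1}(\phi_L^s)^{-1},\qquad(t,s)\in[0,1]^2,
\end{equation*}
in $\Ham(M)$. It equals the identity if $t=0$ or $s=0$. Hence the paths $t\mapsto\Gamma(t,1)$ and $s\mapsto\Gamma(1,s)$ are homotopic with fixed end points. The first path is $\phi_F^t$. The second is the pointwise product of the paths $\phi_{aH}\phi_L^s\phi_{aH}^{-1}$ and $(\phi_L^s)^{-1}$. These are generated by $L_s\circ\phi_{aH}^{-1}$ and $-L_s\circ\phi_L^s$, both of norm $\|L\|$. So their product is generated by a Hamiltonian $G$ with $\|G\|\le2\|L\|$. Theorem \ref{minimal} gives
\begin{equation*}
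2a\max H=\|F\|\le\|G\|\le2\|L\| .
\end{equation*}
Letting $a\to1$, we obtain (\ref{goal}).

The second inequality follows by stabilization, as in \cite{Sch} and \cite{U}. The manifold $M\times T^*S^1$ is tame, and it is strongly semi-positive by assumption. Let $(q,p)$ be the coordinates on $T^*S^1$, let $H$ be as above, and suppose that $\phi_L$ displaces $A\times S^1$. By compactness, $\phi_L$ displaces $\supp H\times\{|p|\le\eta\}$ for some $\eta>0$. Choose $\chi:\R\to[0,1]$ supported in $(-\eta,\eta)$ and equal to $1$ near $0$, and put $H'(z,q,p)=\chi(p)H(z)$.

Along an orbit of $H'$, the quantities $p$ and $H(z)$ are constant, and
\begin{equation*}
\dot z=\chi(p)X_H(z),\qquad\dot q=\chi'(p)H(z).
\end{equation*}
A non-constant contractible orbit of period $T$ must have $\dot q=0$. It therefore gives a non-constant contractible orbit of $H$ of period $\chi(p)T$, whence $T\ge1$. So $H'$ is HZ$^\circ$-admissible. Applying (\ref{goal}) on $M\times T^*S^1$, we conclude that $\max H=\max H'\le\|L\|$.
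\end{pf}

\begin{thebibliography}{99}
\bibitem{B} A. Banyaga, \emph{Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique}, Comment. Math. Helv. 53 (1978), 174--227.
\bibitem{BEM} M. S. Borman, Y. Eliashberg, E. Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015), 281--361.
\bibitem{BIP} D. Burago, S. Ivanov, L. Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. 52 (2008), 221--250.
\bibitem{Ch} Yu. Chekanov, \emph{Invariant Finsler metrics on the space of Lagrangian embeddings}, Math. Z. 234 (2000), 605--619.
\bibitem{CHLS} K. Cieliebak, H. Hofer, J. Latschev, F. Schlenk, \emph{Quantitative symplectic geometry}, MSRI Publications 54 (2007), 1--44.
\bibitem{DR} G. Dimitroglou Rizell, \emph{Exact Lagrangians in four-dimensional symplectisations}, arXiv preprint.
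\bibitem{FGS} U. Frauenfelder, V. Ginzburg, F. Schlenk, \emph{Energy capacity inequalities via an action selector}, Contemp. Math. 387 (2005), 129--152.
\bibitem{HZ} H. Hofer, E. Zehnder, \emph{Symplectic invariants and Hamiltonian dynamics}, Birkh\"auser, 1994.
\bibitem{LM} F. Lalonde, D. McDuff, \emph{The geometry of symplectic energy}, Ann. of Math. 141 (1995), 349--371. Statement numbers refer to arXiv:math/9306216.
\bibitem{LP} F. Lalonde, L. Polterovich, \emph{Symplectic diffeomorphisms as isometries of Hofer's norm}, Topology 36 (1997), 711--727.
\bibitem{MS} D. McDuff, J. Slimowitz, \emph{Hofer-Zehnder capacity and length minimizing Hamiltonian paths}, Geom. Topol. 5 (2001), 799--830.
\bibitem{Mul} M.-P. Muller, \emph{Une structure symplectique sur $\R^6$ avec une sph\`ere lagrangienne plong\'ee et un champ de Liouville complet}, Comment. Math. Helv. 65 (1990), 623--663.
\bibitem{Mur} E. Murphy, \emph{Closed exact Lagrangians in the symplectization of contact manifolds}, arXiv:1304.6620.
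\bibitem{Sch} F. Schlenk, \emph{Applications of Hofer's geometry to Hamiltonian dynamics}, Comment. Math. Helv. 81 (2006), 105--121.
\bibitem{Su} Y. Sugimoto, \emph{The sharp energy-capacity inequality on convex symplectic manifolds}, arXiv:1903.07051.
\bibitem{U} M. Usher, \emph{The sharp energy-capacity inequality}, Commun. Contemp. Math. 12 (2010), 457--473.
\bibitem{Z} E. Zehnder, \emph{Remarks on periodic solutions on hypersurfaces}, in: Periodic solutions of Hamiltonian systems and related topics, Reidel, 1987, 267--279.
\end{thebibliography}

\end{document}
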